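\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=30truemm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\temp}{\mathrm{temp}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\mic}{\mathrm{mic}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\LL}[1]{{}^L\!#1}
\newcommand{\du}[1]{\widehat{#1}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\dfr}[1]{\widehat{\mathfrak{#1}}}
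\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Stable Jacquet modules and a characterization of Arthur packets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a quasi-split connected reductive $p$-adic group with a local Langlands correspondence
which is stable and is compatible with parabolic induction and with Plancherel measures.
We compute all Jacquet modules of all stable characters of $G$ in terms of $L$-parameters.
From this we deduce the conjecture of Cunningham--Hazeltine--Liu--Lo--Ray--Xu
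that stability, the closure order and the Aubert involution single out one packet for each $A$-parameter.
The Kazhdan--Lusztig hypothesis is not used.
The proof compares the Plancherel formula with a vanishing identity for coherent sheaves on a nilpotent cone.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a quasi-split connected reductive group over a $p$-adic field $F$.
An \textbf{$A$-parameter} for $G$ is an admissible homomorphism
\[
\psi \colon W_F \times \SL_2(\C) \times \SL_2(\C) \rightarrow \LL{G}
\]
with $\psi(W_F)$ bounded.
Arthur \cite{Ar1} predicted that $\psi$ gives rise to a stable virtual character of $G$,
whose support is called the \textbf{$A$-packet} $\Pi_\psi$.
His conjecture lists properties of $\Pi_\psi$, but it does not define this set.
Three definitions have been proposed.
\begin{itemize}
\item
For classical groups, one can use \textbf{twisted endoscopy} \cite{Ar3}.
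\item
In general, one can use the \textbf{microlocal geometry} of the space of $L$-parameters \cite{ABV,Vo,CFMMX}.
Stability is then deduced from the Kazhdan--Lusztig hypothesis.
\item
Cunningham--Hazeltine--Liu--Lo--Ray--Xu \cite{CHLLRX} and Ciubotaru--Okada \cite{CO}
suggested using two inequalities for the \textbf{closure order}.
\end{itemize}
To explain the last one, let $\phi_\pi$ be the $L$-parameter of an irreducible representation $\pi$,
and let $\hat\pi$ be its Aubert dual.
Let $\phi_\psi$ be the $L$-parameter attached to $\psi$,
and let $\hat\psi$ be obtained from $\psi$ by exchanging the two copies of $\SL_2(\C)$.
Then \cite[Conjecture 14.1]{CHLLRX} asserts that,
once the local Langlands correspondence for $G$ is given, the stable virtual characters supported on
\begin{equation}\label{set}
\{\pi \in \Irr(G) \mid \phi_\pi \geq \phi_\psi,\ \phi_{\hat\pi} \geq \phi_{\hat\psi}\}
\end{equation}
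form a space of dimension one.
\vskip10pt

We prove this conjecture for every quasi-split $G$, every $p$ and every $\psi$ (Theorem \ref{main3}).
Like the conjecture, the theorem presupposes a local Langlands correspondence.
We require four of its usual desiderata, which are stated in \S\ref{s.hyp}:
compatibility with the Langlands classification,
compatibility of infinitesimal parameters with induction,
Langlands' formula for Harish-Chandra's $\mu$-function, and stability.
Enhanced parameters, endoscopy and Hecke algebra isomorphisms play no role.
We do not prove that the resulting packets are unitary, or that they satisfy endoscopic identities.
\par

The statement is proven in \cite{CHLLRX} for quasi-split classical groups,
assuming that the Aubert involution permutes the microlocal distributions as expected in \cite{CFMMX}.
Ciubotaru--Okada \cite{CO} treat general groups,
assuming both such a compatibility and the Kazhdan--Lusztig hypothesis.
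In the unipotent setting, the compatibility is supplied by Antor--Okada \cite{AO},
following Evens--Mirkovi\'c \cite{EM}.
The geometric ingredient of these works is a rigidity property of $\phi_\psi$,
found by Lo \cite{Lo} for $\GL_n$.
We use it too, and we recall in \S\ref{s.char} the argument of \cite{CO} by lengths of neutral elements.
What is new here is the representation-theoretic part.
We prove the closure relation for standard modules,
and we prove that the Aubert involution acts on stable characters as a Fourier transform (Theorem \ref{main2}).
\vskip10pt

Both facts follow from a formula for Jacquet modules (Theorem \ref{main1}).
If $\Theta_\phi$ is the stable standard character of an $L$-parameter $\phi$,
then its Jacquet module along $P=MN$ is
\[
r_M(\Theta_\phi) = \sum_{\phi' \in \Phi(M)} \chi\bigl(\PP_M^\phi(\phi')\bigr) \cdot \Theta_{\phi'}.
\]
Here $\PP_M^\phi(\phi')$ is the variety of conjugates of $\LL{P}$
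which contain the Weil--Deligne form of $\phi$ and project it to $\phi'$,
and $\chi$ is the Euler characteristic.
For $\GL_n$, this amounts to results of Zelevinsky \cite{Z}.
For symplectic and split odd orthogonal groups,
Xu \cite{X} and Atobe \cite{At} computed Jacquet modules of individual tempered representations
from their parameters, relying on twisted endoscopy.
When the correspondence is constructed from the geometry of Hecke algebras, as in \cite{KL},
formulas of this kind come with the construction.
Our point is that the formula is forced by harmonic analysis, however the correspondence was obtained.
\par

The essential case is that of discrete $\phi$.
The Plancherel formula, applied to a function which vanishes at $1$,
gives a linear relation among the Jacquet modules of all tempered $\Theta_\phi$.
We show that the Euler characteristics satisfy the same relation,
and that this relation determines the discrete terms from the others.
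The first relation is analogous to Opdam's generating function for the trace of an Iwahori--Hecke algebra \cite{O}.
For the second, we use the decomposition along nilpotent orbits
which Kazhdan--Okounkov \cite{KO} introduced for the unramified Eisenstein spectrum.
\vskip10pt

In \S\ref{s.rep}, we collect what we need from harmonic analysis.
In \S\ref{s.LLC}, we set up the corresponding operations on $L$-parameters and list our hypotheses.
The main theorems and two examples are in \S\ref{s.main}, and the proofs occupy \S\ref{s.pf}.

\subsection*{Notation}
The field $F$ is a finite extension of $\mathbb{Q}_p$ with residue field of order $q$,
Weil group $W_F$ and inertia group $I_F$.
We transport the absolute value of $F^\times$ to $W_F$, and fix $\Fr \in W_F$ with $|\Fr| = q$.
Groups over $F$ are identified with their groups of $F$-points.
\par

Fix a Borel pair of $G$, with relative Weyl group $W$.
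All Levi subgroups are standard.
For a Levi subgroup $M$, let $P=MN$ be the standard parabolic subgroup, $A_M$ the split center,
and $\rk M$ the semisimple $F$-rank.
Put $W(M) = N_G(M)/M$ and $\delta_P(m) = |\det(\Ad(m)|\Lie N)|$.
An element $\nu$ of the complexification of $\fr{a}_M^* = X^*(M)_F \otimes \R$
defines an unramified character $\omega_\nu$ of $M$, and we write $\sigma_\nu = \sigma \otimes \omega_\nu$.
\par

We use $\LL{G} = \du{G} \rtimes \Gamma$ with $\Gamma$ a finite Galois group.
Put $\du{A}_M = (Z(\du{M})^\Gamma)^\circ$, so that $X_*(\du{A}_M) = X^*(M)_F$.
Gothic letters denote Lie algebras, and $B$ is the Killing form of $\dfr{g}$.
We write $\int u \, d\chi$ for the integral of a constructible function $u$
against the Euler characteristic with compact supports.

\section{Jacquet modules and the Plancherel formula}\label{s.rep}
The results of this section do not involve $L$-parameters.

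\subsection{Virtual characters}
Let $R(G)$ be the complex vector space with basis $\Irr(G)$.
We regard its elements as distributions.
The \textbf{support} of an element is the set of irreducible representations which occur in it.
For Levi subgroups $M \subset L$,
normalized induction and the normalized Jacquet functor give maps $i_M^L$ and $r_M^L$.
We omit $L$ when $L=G$.
If $w \in W$ carries $M$ to a standard Levi subgroup $wM$, then $i_{wM} \circ w = i_M$.
The geometric lemma reads
\begin{equation}\label{mackey}
r_M \circ i_L = \sum_w i^M_{M \cap wL} \circ w \circ r^L_{L \cap w^{-1}M},
\end{equation}
where $w$ runs over the representatives of minimal length of $W_M \backslash W/W_L$ (see \cite[\S5]{BDK}).
\par

Each $\pi \in \Irr(G)$ is the unique irreducible subrepresentation of some $i_M(\tau_\nu)$,
where $\tau$ is tempered and $\nu \in \fr{a}_M^*$ is negative on the coroots of $N$.
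The class $I(\pi) \in R(G)$ of this representation is the \textbf{standard module} of $\pi$.
Standard modules form a basis of $R(G)$.
If $\sigma$ is an unramified twist of a discrete series representation of $M$,
then $i_M(\sigma)$ is a sum of standard modules, and each standard module occurs in such a sum.

\begin{thm}[Aubert \cite{Au}]\label{aubert}
Put $D_G = \sum_M (-1)^{\rk M} i_M \circ r_M$.
This is an involution, and $D_G(\pi) = \pm\hat\pi$ with $\hat\pi$ irreducible for $\pi \in \Irr(G)$.
We have $D_G \circ i_M = i_M \circ D_M$.
If $w \in W$ carries the opposite of $P$ to a standard parabolic subgroup,
then $r_M \circ D_G = w^{-1} \circ D_{wM} \circ r_{wM}$.
\end{thm}

An element of $R(G)$ is \textbf{stable} if it kills every function
whose strongly regular stable orbital integrals vanish.

\begin{thm}\label{stab}
\begin{enumerate}
\item
The maps $i_M$ and $r_M$ preserve stability \cite[\S2]{Hi}.
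\item
If $f \in C_c^\infty(G)$ is killed by all stable elements of $R(G)$,
then its strongly regular stable orbital integrals vanish \cite[\S6]{Ar2}, \cite[Chapter XI]{MW},
and hence $f(1)=0$ \cite[\S3]{Ko}.
\end{enumerate}
\end{thm}

\subsection{The Plancherel formula}
Fix Haar measures on all Levi subgroups, compatibly with conjugation by $W$.
Let $\Irr_2(M)$ be the unitary discrete series of $M$,
and let $p_M$ be the restriction of the Plancherel measure of $M$ to $\Irr_2(M)$.
Its pullback by $\sqrt{-1}\fr{a}_M^* \ni \nu \mapsto \sigma_\nu$
is the formal degree $d(\sigma)$ times a Haar measure independent of $\sigma$.
Harish-Chandra's formula \cite{W} is
\begin{equation}\label{planch}
f(1) = \sum_{M/\sim} \frac{1}{|W(M)|} \int_{\Irr_2(M)} i_M(\sigma)(f) \, \mu_M^G(\sigma) \, dp_M(\sigma),
\end{equation}
where $M$ runs over the Levi subgroups up to conjugacy.
All constants are absorbed in $\mu_M^G$.

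\begin{lem}\label{test}
Let $M \not= G$ and $f \in C_c^\infty(M)$.
Take $a \in A_M$ with $|\alpha(a)|<1$ for all roots $\alpha$ of $N$, and put $f_n(m) = f(a^{-n}m)$.
If $n$ is large, then $\delta_P<1$ on the support of $f_n$,
and there is $f_n^G \in C_c^\infty(G)$ such that
\[
f_n^G(1) = 0, \qquad \pi(f_n^G) = r_M(\pi)(f_n) \quad\text{for all } \pi \in R(G).
\]
\end{lem}
\begin{proof}
Choose a compact open subgroup with an Iwahori factorization $K = K_NK_MK_{\overline{N}}$
such that $f$ is bi-$K_M$-invariant and $a$ is positive.
Here $m \in M$ is called positive if $mK_Nm^{-1} \subset K_N$ and $m^{-1}K_{\overline{N}}m \subset K_{\overline{N}}$.
Let $T_m$ and $T^M_m$ be the bi-invariant probability measures on $KmK$ and $K_MmK_M$.
For positive $m$ and irreducible $\pi$, the following facts are standard (see \cite[\S4.1]{Ca}).
We have $T_mT_a = T_{ma} = T_aT_m$.
The projection $\pi^K \rightarrow r_M(\pi)^{K_M}$ is surjective, and intertwines $\delta_P(m)^{-1/2}T_m$ with $T^M_m$.
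The operator $T_a$ is nilpotent on its kernel.
Hence $T_{ma}$ is also nilpotent on the kernel,
so that $\delta_P(ma)^{-1/2}T_{ma}$ and $T^M_{ma}$ have the same trace.
\par

For large $n$, the function $f_n$ is a linear combination of such $T^M_{ma}$, with $\delta_P(ma)<1$.
Let $f_n^G$ be the same combination of the $\delta_P(ma)^{-1/2}T_{ma}$.
Since $ma \notin K$, it vanishes at $1$.
\end{proof}

\section{Local Langlands correspondence}\label{s.LLC}
We first work on the dual side. The correspondence itself enters in \S\ref{s.hyp}.

\subsection{$L$-parameters}\label{s.par}
We refer to \cite{Bo,Vo,SZ,CFMMX} for this subsection.
Let $\Phi(G)$ be the set of $\du{G}$-conjugacy classes of $L$-parameters
$\phi \colon W_F \times \SL_2(\C) \rightarrow \LL{G}$,
and let $\iota \colon \Phi(M) \rightarrow \Phi(G)$ be the natural map.
The \textbf{twist} of $\phi \in \Phi(M)$ by $\nu \in \fr{a}_M^* \otimes \C = \Lie \du{A}_M$ is
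$\phi_\nu(v,g) = \phi(v,g)|v|^\nu$.
We call $\phi \in \Phi(G)$
\begin{itemize}
\item
\textbf{tempered} if $\phi(W_F)$ is bounded;
\item
\textbf{discrete} if $Z_{\du{G}}(\phi)^\circ = \du{A}_G$;
\item
\textbf{supercuspidal} if it is discrete and trivial on $\SL_2(\C)$.
\end{itemize}
Let $\Phi_2(G) \subset \Phi_\temp(G)$ be the sets of tempered discrete and of tempered parameters.
A discrete parameter is a twist of an element of $\Phi_2(G)$ by a unique real $\nu$, its exponent.
Each $\phi \in \Phi(G)$ equals $\iota(\phi_M)$ for a discrete $\phi_M$,
and $(M,\phi_M)$ is unique up to $W$.
It also has a \textbf{Langlands decomposition} $\phi = \iota((\phi_0)_\nu)$,
where $\phi_0$ is a tempered parameter of some $M$,
and $\nu \in \fr{a}_M^*$ has negative eigenvalues on $\dfr{n}$.
\par

Let $(e_\phi, h_\phi, e_\phi^-)$ be the image of the standard $\fr{sl}_2$-triple.
The \textbf{infinitesimal parameter} of $\phi$ is $\lambda_\phi(v) = \phi(v,1)|v|^{h_\phi/2}$.
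We also view it as an $L$-parameter trivial on $\SL_2(\C)$.
For such $\lambda$, put
\[
H_\lambda = Z_{\du{G}}(\lambda), \qquad
V_\lambda^{\pm} = \{x \in \dfr{g} \mid \Ad(\lambda(v))x = |v|^{\pm1}x \text{ for } v \in W_F\},
\qquad V_\lambda = V_\lambda^+.
\]
The finite set $\Phi_\lambda$ of parameters with infinitesimal parameter $\lambda$
is in bijection with the $H_\lambda$-orbits in $V_\lambda$ by $\phi \mapsto C_\phi = H_\lambda e_\phi$,
and with those in $V_\lambda^-$ by $\phi \mapsto C_\phi^- = H_\lambda e_\phi^-$.
All orbits are cones.
We write $\phi \leq \phi'$ if both lie in one $\Phi_\lambda$ and $C_\phi \subset \overline{C_{\phi'}}$.
\par

We can write $\lambda = \iota(\lambda_M)$ with $\lambda_M$ supercuspidal, and we put $\rk\lambda = \rk M$.
If $\lambda = \lambda_M$ has exponent $\nu$, then $\ad\nu$ acts by $\pm1$ on $V_\lambda^\pm$.
Hence $V_\lambda^\pm \cap \dfr{m} = 0$.
One can choose $(M,\lambda_M)$ with $\nu$ dominant, and then $V_\lambda \subset \dfr{n}$.
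\par

The pinning gives an antiholomorphic involution $\kappa$ of $\LL{G}$
whose fixed group $\LL{K} = \du{K} \rtimes \Gamma$ is a maximal compact subgroup.
It preserves each $\LL{M}$, and exchanges $\dfr{n}$ with the opposite nilradical $\dfr{n}^-$.
Call $\lambda$ \textbf{adapted} if $\lambda(v) = \lambda_0(v)|v|^\nu$,
where $\lambda_0$ has values in $\LL{K}$ and commutes with $\nu \in \sqrt{-1}\Lie\du{K}$.
Each $\phi$ has a representative such that $\lambda_\phi$ is adapted and $\kappa(e_\phi) = -e_\phi^-$.
By the Cartan decomposition, conjugate adapted parameters are conjugate under $\du{K}$.
Therefore, for adapted $\lambda$,
\begin{equation}\label{kappa}
\kappa(H_\lambda) = H_\lambda, \qquad \kappa(C_\phi) = C_\phi^- \quad (\phi \in \Phi_\lambda).
\end{equation}

\subsection{Jacquet modules of $L$-parameters}
For $\phi \in \Phi(G)$ with $\lambda = \lambda_\phi$, consider the projective variety
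\[
\PP_M^\phi = \{g\du{P} \in \du{G}/\du{P} \mid g^{-1}\lambda(W_F)g \subset \LL{P},\ \Ad(g)^{-1}e_\phi \in \dfr{p}\}.
\]
The Zariski closure of $\lambda(W_F)$ is reductive.
Hence a point $y \in \PP_M^\phi$ has a representative $g$ such that $g^{-1}\lambda g$ has values in $\LL{M}$.
This homomorphism and the projection of $\Ad(g)^{-1}e_\phi$ to $\dfr{m}$ define $\phi_y \in \Phi(M)$.
For the same reason, the $H_\lambda$-orbits in the fixed locus of $\lambda$ on $\du{G}/\du{P}$ are open in it,
so they are finite in number.
Thus $y \mapsto \phi_y$ has finitely many fibers $\PP_M^\phi(\phi')$, and they are constructible.
On the vector spaces $\C[\Phi(M)]$ with bases $\Phi(M)$, we define
\[
i_M[\phi'] = [\iota(\phi')], \qquad
r_M[\phi] = \sum_{\phi' \in \Phi(M)} \chi\bigl(\PP_M^\phi(\phi')\bigr)[\phi'].
\]
\par

Suppose that $\lambda$ has values in $\LL{M}$, and put $Q = H_\lambda \cap \du{P}$.
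Then $H_\lambda/Q$ is a disjoint union of flag varieties.
The points $y$ such that $\lambda_{\phi_y}$ is $\du{M}$-conjugate to $\lambda$ form the variety
\begin{equation}\label{piece}
\{gQ \in H_\lambda/Q \mid \Ad(g)^{-1}e_\phi \in V_\lambda \cap \dfr{p}\}.
\end{equation}
The next lemma is a form of Lusztig's resolution of orbit closures \cite{Lu}.

\begin{lem}\label{lang}
Let $\phi = \iota(\phi_M)$ with $\phi_M = (\phi_0)_\nu$ be a Langlands decomposition, and put $\lambda = \lambda_{\phi_M}$.
\begin{enumerate}
\item
If $r_M[\phi']$ involves a parameter of $M$ with infinitesimal parameter $\lambda$, then $\phi' \leq \phi$.
\item
The coefficient of $[\phi_M]$ in $r_M[\phi]$ is $1$.
\item
If $M=G$, then $C_\phi$ is dense in $V_\lambda$.
In particular, a discrete parameter is determined by its infinitesimal parameter.
\end{enumerate}
\end{lem}
\begin{proof}
Write $e = e_\phi$ and $h = h_\phi$.
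Inside the centralizer of $\phi_0(W_F)$ in $\dfr{g}$,
the spaces $\fr{h}_\lambda$ and $V_\lambda$ are the eigenspaces of $\ad(h/2+\nu)$ for $0$ and $1$.
Where $\ad\nu$ has the eigenvalue $c \leq 0$, they have $h$-weights $-2c \geq 0$ and $2-2c$.
The theory of $\fr{sl}_2$ then gives $[\fr{q},e] = V_\lambda \cap \dfr{p}$,
so $Qe$ is open and dense in $V_\lambda \cap \dfr{p}$.
This proves (3), and (1) follows by \eqref{piece}.
\par

The centralizer of $e$ lies in the parabolic subgroup defined by $h$.
On $H_\lambda$, the elements $h/2$ and $-\nu$ act in the same way. Hence $Z_{H_\lambda}(e) \subset Q$.
It follows that the open orbit in $H_\lambda \times^Q (V_\lambda \cap \dfr{p})$ maps bijectively to $C_\phi$.
Its complement is invariant and has smaller dimension, so its image misses $C_\phi$.
Thus \eqref{piece} is one point, which proves (2).
\end{proof}

\subsection{A measure on tempered parameters}
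Let $X_G$ be the set of homomorphisms $W_F \times \SU(2) \rightarrow \LL{K}$
which are restrictions of $L$-parameters.
Then $\Phi_\temp(G) = X_G/\du{K}$.
Let $\theta$ be the restriction of an element of $X_G$ to $I_F \times \SU(2)$,
and let $K_\theta$ be its centralizer in $\du{K}$.
An extension $\phi_{\theta,s} \in X_G$ of $\theta$ is determined by its value $s$ at $\Fr$,
and these values form a coset $\widetilde{K}_\theta$ of $K_\theta$.
Hence
\[
X_G = \bigsqcup_{\theta} \du{K} \times^{K_\theta} \widetilde{K}_\theta,
\]
where $\theta$ is taken up to $\du{K}$-conjugacy.
We equip each of these compact manifolds with the probability measure
coming from the Haar measures on $\du{K}$ and $\widetilde{K}_\theta$.
\par

Let $\rho$ be a self-dual representation of $\LL{G}$, and let $\phi = \phi_{\theta,s}$.
Write the $I_F$-invariants of $\rho \circ \phi$ as $\bigoplus_{k \geq 0} \rho_k \boxtimes \Sym^k\C^2$.
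Let $c$ be the Artin conductor of $\rho \circ \phi|W_F$, which depends only on $\phi|I_F$. Put
\[
\beta(\phi,\rho) = q^{(c + \sum_k k\dim\rho_k)/2} \cdot
\frac{\prod_{k \geq 1}\det(1-q^{-k/2}s \mid \rho_k)}{\prod_{k \geq 0}\det(1-q^{-1-k/2}s \mid \rho_k)}.
\]
Since each $\rho_k$ is self-dual and unitary, this is a positive number.
For an additive character of order zero, the definition of the $\gamma$-factor gives
\begin{equation}\label{gamma}
|\gamma(0,\phi,\rho)| = \beta(\phi,\rho)\det(1-s \mid \rho_0).
\end{equation}
We define a measure $\hat{p}_G$ on $\Phi_\temp(G)$ by
\[
\int u \, d\hat{p}_G = \sum_\theta \int_{\widetilde{K}_\theta} u(\phi_{\theta,s}) \, \beta(\phi_{\theta,s},\dfr{g}) \, ds.
\]
It is a form of the measure of Hiraga--Ichino--Ikeda \cite{HII}.
If $\phi_{\theta,s}$ is discrete, the orbit of $s$ under $K_\theta$ and unitary twists is open and closed in $\widetilde{K}_\theta$.
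So each orbit of unitary twists in $\Phi_2(G)$ has finite positive measure,
and only finitely many orbits have a given restriction to $I_F$.

\begin{lem}\label{weyl}
For every integrable function $u$ on $\Phi_\temp(G)$, we have
\[
\int u \, d\hat{p}_G = \sum_{M/\sim} \frac{1}{|W(M)|}
\int_{\Phi_2(M)} u(\iota(\phi)) \, |\gamma(0,\phi,\dfr{g}/\dfr{m})| \, d\hat{p}_M(\phi).
\]
\end{lem}
\begin{proof}
Put $\du{K}_M = \du{K} \cap \du{M}$, and let $X_M^\disc \subset X_M$ be the discrete locus.
Consider the conjugation map $c_M \colon \du{K} \times^{\du{K}_M} X_M^\disc \rightarrow X_G$.
On the piece indexed by $\theta$, it is induced from
$K_\theta \times^{K_{M,\theta}} \widetilde{K}_{M,\theta} \rightarrow \widetilde{K}_\theta$.
As in Weyl's integration formula, its Jacobian for the probability measures is
$\det(1-s \mid (\dfr{g}/\dfr{m})^\theta)$.
By \eqref{gamma}, the product of this Jacobian with $\beta(\phi,\dfr{g})$ is
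$|\gamma(0,\phi,\dfr{g}/\dfr{m})|\,\beta(\phi,\dfr{m})$.
\par

It remains to count preimages.
By Sard's theorem, we may consider only those $\phi \in X_G$ which are regular values of all $c_M$.
After conjugation, $\phi \in X_M^\disc$ for some $M$, and regularity means that $Z_{\du{G}}(\phi)^\circ = \du{A}_M$.
Then $k^{-1}\phi k$ lies in $X_{M'}^\disc$ if and only if $k\du{A}_{M'}k^{-1} = \du{A}_M$.
So $\phi$ has preimages only for the class of $M$,
and their number is $|N_{\du{K}}(\du{A}_M)/\du{K}_M| = |W(M)|$.
\end{proof}

\subsection{The microlocal basis}
Let $\CC_\lambda$ be the space of functions on $\Phi_\lambda$, i.e., the dual of $\C[\Phi_\lambda]$.
We identify it with the $H_\lambda$-invariant functions on $V_\lambda$, and also with those on $V_\lambda^-$.
The form $B$ puts $V_\lambda$ and $V_\lambda^-$ in duality.
The \textbf{Fourier transform} of a conic constructible function $u$ on $V_\lambda$ is
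\[
\FF u(x') = \int_{B(x,x')=0} u(x) \, d\chi - \int_{B(x,x')=1} u(x) \, d\chi \qquad (x' \in V_\lambda^-).
\]
It gives an operator on $\CC_\lambda$.
For a linear subspace $E$, we have $\FF\one_E = \one_{E^\perp}$.
\par

For an irreducible closed cone $Z \subset V_\lambda$, let $\Eu_Z$ be its local Euler obstruction.
Let $Z^* \subset V_\lambda^-$ be the dual cone, i.e., the closure of the set of conormal vectors at smooth points of $Z$.
The Fourier transform preserves characteristic cycles \cite[\S7]{Br}.
In terms of functions, this says that
\begin{equation}\label{ern}
\FF\Eu_Z = (-1)^{\dim Z + \dim Z^* + \dim V_\lambda} \Eu_{Z^*}
\end{equation}
(see also \cite{Er}).
Let $\Eu_\phi \in \CC_\lambda$ be the sum of $\Eu_Z$ over the components $Z$ of $\overline{C_\phi}$.
By \eqref{kappa}, the components of $\overline{C_\phi^-}$ give the same element of $\CC_\lambda$.
The cones $Z^*$ are the components of $\overline{C^-_{\hat\phi}}$ for a unique $\hat\phi \in \Phi_\lambda$,
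the \textbf{Pyasetskii dual} of $\phi$.
By biduality, $\phi \mapsto \hat\phi$ is bijective. We obtain
\begin{equation}\label{feu}
\FF\Eu_\phi = \varepsilon_\phi \Eu_{\hat\phi}, \qquad
\varepsilon_\phi = (-1)^{\dim C_\phi + \dim C_{\hat\phi} + \dim V_\lambda}.
\end{equation}
Using \eqref{kappa} again, we see that $\phi \mapsto \hat\phi$ is an involution.
\par

The function $\Eu_\phi$ takes the value $1$ at $\phi$, and vanishes at $\phi'$ unless $\phi' \leq \phi$.
So these functions form a basis of $\CC_\lambda$.
The dual basis $\{\eta_\phi\}$ satisfies
\begin{equation}\label{tri}
\eta_\phi \in [\phi] + \sum_{\phi' > \phi} \mathbb{Z}[\phi'].
\end{equation}

\subsection{Hypotheses and stable characters}\label{s.hyp}
From now on, we assume that each Levi subgroup $M$, including $G$, is given a surjection
\[
\Irr(M) \rightarrow \Phi(M), \quad \pi \mapsto \phi_\pi
\]
with finite fibers $\Pi_\phi$.
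We write $\lambda_\pi$ for $\lambda_{\phi_\pi}$.
We require the following for all $M \subset L$.
\begin{enumerate}
\item[(H1)]
The maps commute with unramified twists and with conjugation by $W$,
and the inverse image of $\Phi_2(M)$ is $\Irr_2(M)$.
If $\sigma$ is a twist of an element of $\Irr_2(M)$, and $I(\pi)$ is one of the standard modules whose sum is $i_M^L(\sigma)$,
then $\phi_\pi = \iota(\phi_\sigma)$.
\item[(H2)]
If $\sigma \in \Irr(M)$ and $\pi$ is a constituent of $i_M^L(\sigma)$, then $\lambda_\pi = \iota(\lambda_\sigma)$.
\item[(H3)]
The Haar measures can be chosen, and are chosen, so that
$\mu_M^L(\sigma) = |\gamma(0,\phi_\sigma,\dfr{l}/\dfr{m})|$ for $\sigma \in \Irr_2(M)$.
\item[(H4)]
The stable subspace of $R(M)$ has a basis indexed by $\Phi(M)$,
whose member indexed by $\phi$ is a linear combination of the $I(\pi)$ with $\pi \in \Pi_\phi$.
\end{enumerate}
For (H1), (H2) and (H4), see \cite{Bo,Ha,Vo}.
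Hypothesis (H3) is Langlands' conjecture on Plancherel measures.
Shahidi \cite{Sh} proved it for generic $\sigma$, with his $\gamma$-factors in place of Artin's.
A condition of this type is also the starting point of \cite{HSX}.
\par

By (H1), the map $\Irr_2(M) \rightarrow \Phi_2(M)$ is a finite covering over each orbit of unitary twists.
Both $p_M$ and $\hat{p}_M$ are invariant under these twists.
Hence there is a unique positive twist-invariant function $m$ on $\Irr_2(M)$ such that
\[
\int_{\Irr_2(M)} u \, dp_M = \int_{\Phi_2(M)} \sum_{\sigma \in \Pi_\phi} m(\sigma)u(\sigma) \, d\hat{p}_M(\phi)
\]
for all integrable $u$.
On each packet, $m(\sigma)$ is proportional to $d(\sigma)$.
We extend $m$ to non-unitary twists by invariance, and put
\[
\Theta_\phi = \sum_{\sigma \in \Pi_{\phi_M}} m(\sigma) \, i_M(\sigma)
\qquad\text{for } \phi = \iota(\phi_M) \text{ with } \phi_M \text{ discrete}.
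\]
This does not depend on the choice of $(M,\phi_M)$.
We obtain linear maps $\Theta \colon \C[\Phi(L)] \rightarrow R(L)$,
which commute with induction, twists and conjugation.
By (H1), $\Theta_\phi$ is a combination of all $I(\pi)$ for $\pi \in \Pi_\phi$, with positive coefficients.
We compare it with the Whittaker normalization in \S\ref{s.norm}.

\begin{prop}\label{basis}
\begin{enumerate}
\item
The $\Theta_\phi$ form a basis of the stable subspace of $R(G)$.
\item
For $f \in C_c^\infty(G)$, we have $f(1) = \int \Theta_\phi(f) \, d\hat{p}_G(\phi)$.
\end{enumerate}
\end{prop}
\begin{proof}
Assertion (2) follows from \eqref{planch}, (H3) and Lemma \ref{weyl}.
For (1), by (H4) and Theorem \ref{stab} (1), it suffices to show that $\Theta_\phi$ is stable for $\phi \in \Phi_2(M)$.
We argue as in \cite[\S9]{Sh}.
Let $\sum_{\sigma \in \Pi_\phi} b(\sigma)\sigma$ be the basis element in (H4),
and take any function $c$ on $\Pi_\phi$ with $\sum_\sigma b(\sigma)c(\sigma) = 0$.
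By the trace Paley--Wiener theorem \cite{BDK}, there is $f_\sigma \in C_c^\infty(M)$ whose trace on a standard module $I$
is the number of unramified characters $\omega$ with $\sigma \otimes \omega = I$.
By \eqref{planch}, $f_\sigma(1)/d(\sigma)$ is a positive constant.
\par

Put $f = \sum_\sigma c(\sigma)f_\sigma$.
A basis element in (H4) kills $f$ unless it is indexed by a twist of $\phi$.
In that case its value is a multiple of $\sum_\omega\sum_\sigma b(\sigma \otimes \omega)c(\sigma)$,
where $\omega$ runs over the stabilizer of $\Pi_\phi$.
Twisting preserves stability, so $\sigma \mapsto b(\sigma \otimes \omega)$ is proportional to $b$, and this value is also zero.
Theorem \ref{stab} (2) now gives $\sum_\sigma d(\sigma)c(\sigma) = 0$.
Hence $d$, and with it $m$, is proportional to $b$ on $\Pi_\phi$.
\end{proof}

\section{Description of Jacquet modules and $A$-packets}\label{s.main}
Throughout this section, $G$ is any quasi-split connected reductive group over $F$, and (H1)--(H4) are in force.

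\subsection{Statements}
The first main theorem computes the Jacquet modules of stable characters.

\begin{thm}\label{main1}
For every $\phi \in \Phi(G)$ and every Levi subgroup $M$, we have
\[
r_M(\Theta_\phi) = \sum_{\phi' \in \Phi(M)} \chi\bigl(\PP_M^\phi(\phi')\bigr) \cdot \Theta_{\phi'}.
\]
In other words, $r_M \circ \Theta = \Theta \circ r_M$.
\end{thm}

Put $\Theta_\phi^\mic = \Theta(\eta_\phi)$.
The second main theorem concerns the closure order and the Aubert involution.

\begin{thm}\label{main2}
\begin{enumerate}
\item
If $\pi$ is a constituent of the standard module $I(\pi')$, then $\phi_\pi \geq \phi_{\pi'}$.
\item
For $\phi \in \Phi_\lambda$, we have
$D_G(\Theta_\phi^\mic) = (-1)^{\rk\lambda}\varepsilon_\phi \cdot \Theta_{\hat\phi}^\mic$.
\end{enumerate}
\end{thm}

For an $A$-parameter $\psi$, put
$\phi_\psi(v,g) = \psi(v,g,\diag(|v|^{1/2},|v|^{-1/2}))$ and $\hat\psi(v,g,g') = \psi(v,g',g)$.
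The third main theorem is \cite[Conjecture 14.1]{CHLLRX}.

\begin{thm}\label{main3}
For every $A$-parameter $\psi$, the stable virtual characters supported on the set \eqref{set}
form a one-dimensional space. It is spanned by $\Theta^\mic_{\phi_\psi}$.
\end{thm}

We can therefore define $\Pi_\psi$ as the support of $\Theta^\mic_{\phi_\psi}$.

\begin{cor}\label{packets}
\begin{enumerate}
\item
We have $\Pi_{\phi_\psi} \subset \Pi_\psi$, with equality if $\psi$ is trivial on the second $\SL_2(\C)$.
\item
No proper subset of $\Pi_\psi$ supports a nonzero stable virtual character.
\item
We have $\Pi_{\hat\psi} = \{\hat\pi \mid \pi \in \Pi_\psi\}$.
\item
If $\psi$ comes from an $A$-parameter $\psi_M$ for $M$,
then $\Theta^\mic_{\phi_\psi} = i_M(\Theta^\mic_{\phi_{\psi_M}})$.
\end{enumerate}
\end{cor}

Property (3) of $A$-packets was conjectured by Hiraga \cite{Hi}.

\begin{rem}
Suppose in addition that the Kazhdan--Lusztig hypothesis holds,
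and that the $\Theta_\phi$ are the usual standard packet sums up to a factor depending only on $\lambda_\phi$ (cf.\ \S\ref{s.norm}).
Then Kashiwara's index theorem identifies $\Theta_\phi^\mic$ with a multiple of Vogan's microlocal distribution on $G$.
In this situation, Theorem \ref{main2} (2) is the compatibility expected in \cite[\S10.3.4]{CFMMX}, for the quasi-split form.
\end{rem}

\subsection{Examples}
We write $S_a$ for the irreducible representation of $\SL_2(\C)$ of dimension $a$.

\begin{ex}
Let $G = \SO_{11}$, $M = \GL_1 \times \SO_9$ and $\phi = S_2 \oplus S_4 \oplus S_4$.
Then $\PP_M^\phi$ is the variety of highest weight lines in $\phi$, which is the disjoint union of a point and $\mathbb{P}^1$.
The multiplicity space of $S_4$ is a quadratic plane,
so this $\mathbb{P}^1$ consists of two isotropic points and a copy of $\C^\times$.
The last piece has Euler characteristic zero. Hence
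\[
r_M(\Theta_\phi) = |\cdot|^{1/2} \otimes \Theta_{S_4 \oplus S_4}
+ 2\,|\cdot|^{3/2} \otimes \Theta_{|\cdot|^{1/2}S_3 \oplus S_2 \oplus |\cdot|^{-1/2}S_3}.
\]
This agrees with the sum of the two Jacquet modules found in \cite[\S4.2]{At}.
\end{ex}

\begin{ex}
Let $G$ be of type $G_2$, and let $\lambda$ be the infinitesimal parameter
of the subregular discrete parameter which is trivial on $W_F$.
Then $V_\lambda$ is the space of binary cubic forms.
Its orbits $C_0, \dots, C_3$ have dimensions $0,2,3,4$, and all come from $A$-parameters \cite{CFZ}.
The closure of $C_1$ is the cone over the twisted cubic, so $\Eu_1(C_0) = -1$.
The closure of $C_2$ is the dual cone, and has a transversal cusp along $C_1$.
So $\Eu_2(C_1) = 2$, and $\Eu_2(C_0) = 1$ by \eqref{ern}.
The four stable characters in Theorem \ref{main3} are therefore
\[
\Theta_3, \qquad \Theta_2 - \Theta_3, \qquad \Theta_1 - 2\Theta_2 + \Theta_3, \qquad
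\Theta_0 + \Theta_1 - 3\Theta_2 + \Theta_3.
\]
\end{ex}

\section{Proof of main theorems}\label{s.pf}
The first three subsections take place on the dual side.
Theorem \ref{main1} is proven in \S\ref{s.disc}, and the other results are then deduced from it.

\subsection{Formal properties}

\begin{lem}\label{formal}
The maps $r_M$ on the spaces $\C[\Phi(L)]$ are transitive, commute with twists, and satisfy \eqref{mackey}.
\end{lem}
\begin{proof}
The assertion on twists is clear.
For $M' \subset M$, the fiber of $\PP_{M'}^\phi \rightarrow \PP_M^\phi$ over $y$
is the variety $\PP_{M'}^{\phi_y}$ formed in $\du{M}$. This gives transitivity.
\par

Let $\phi$ have values in $\LL{L}$.
The torus $\du{A}_L$ acts on each $\PP_M^\phi(\phi')$,
and passing to fixed points does not change the Euler characteristic.
Its fixed locus in $\du{G}/\du{P}$ is the disjoint union of the varieties $\du{L}w^{-1}\du{P}/\du{P}$,
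where $w$ runs over the minimal double coset representatives in the absolute Weyl group.
The group $\lambda_\phi(W_F)$ permutes these varieties through $\Gamma$.
So only the $\Gamma$-fixed $w$ contribute, and these are the elements in \eqref{mackey}.
Choose a $\Gamma$-fixed lift of such $w$ to $\du{G}$.
Then $g \mapsto gw^{-1}\du{P}$ identifies the variety $\PP^\phi_{L \cap w^{-1}M}$ formed in $\du{L}$
with the corresponding part of $\PP_M^\phi$,
and it changes the parameter $\phi_y$ to the image of $w\phi_y$ in $\Phi(M)$.
\end{proof}

\begin{lem}\label{detect}
If $\eta \in \C[\Phi(G)]$ satisfies $r_M(\eta) = 0$ for all $M \not= G$,
then $\eta$ is a linear combination of supercuspidal parameters.
\end{lem}
\begin{proof}
Since $\iota(\lambda_{\phi_y}) = \lambda_\phi$, we may assume that $0 \not= \eta \in \C[\Phi_\lambda]$.
If $\lambda$ is supercuspidal, then $\Phi_\lambda = \{\lambda\}$. Suppose that it is not.
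Take a minimal $\phi$ occurring in $\eta$, with Langlands decomposition $\iota(\phi_M)$.
By Lemma \ref{lang}, $[\phi_M]$ occurs in $r_M(\eta)$.
Hence $M=G$, the orbit $C_\phi$ is dense, and $\eta$ is a multiple of $[\phi]$.
Now choose a proper Levi subgroup $M$ and a representative $\lambda$ with values in $\LL{M}$
such that $V_\lambda \subset \dfr{n}$, as in \S\ref{s.par}.
Then \eqref{piece} is all of $H_\lambda/Q$, whose Euler characteristic is positive.
Thus $r_M[\phi] \not= 0$, which is a contradiction.
\end{proof}

\subsection{An identity on the nilpotent cone}
Let $J$ be a complex linear algebraic group with reductive identity component.
For a homomorphism $\varphi \colon \SL_2(\C) \rightarrow J$, we use the following notation.
\begin{itemize}
\item
$(e,h,e^-)$ is the associated triple, and $O$ is the $J$-orbit of $e$.
\item
$K_\varphi$ is a maximal compact subgroup of $Z_J(\varphi)$, with Haar measure $ds$ of mass one.
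\item
$\fr{j} = \bigoplus_{k \geq 0} \fr{j}_k \boxtimes \Sym^k\C^2$ under $Z_J(\varphi) \times \SL_2(\C)$,
so that $\dim O = \sum_k k\dim\fr{j}_k$.
\item
$\fr{r}$ is the Lie algebra of the unipotent radical of $Z_J(e)$, and $\fr{s} = \ker(\ad e^-)$.
\end{itemize}
Let $J \times \Gm$ act on $\fr{j}$ by $(g,z)x = z^2\Ad(g)x$.
For $s \in K_\varphi$, the element
\[
g_{s,z} = (s\,\varphi(\diag(z^{-1},z)),\, z)
\]
fixes $e$.
It acts on $\fr{s} \subset \fr{j}$, which we identify with the normal space to $O$ at $e$.
It also acts on $\fr{r}$ by conjugation.
Since $\fr{j}_k$ is self-dual, we have
\begin{equation}\label{dets}
\det(1-g_{s,z} \mid \fr{s}) = \prod_{k \geq 0}\det(1-z^{k+2}s \mid \fr{j}_k), \quad
\det(1-g_{s,z} \mid \fr{r}^*) = \prod_{k \geq 1}\det(1-z^{k}s \mid \fr{j}_k).
\end{equation}
The idea of the following lemma is due to Kazhdan--Okounkov \cite{KO}.

\begin{lem}\label{ko}
Let $\GG$ be a $(J \times \Gm)$-equivariant coherent sheaf on $\fr{j}$ supported on the nilpotent cone,
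and let $\GG|_e$ be the class of its derived fiber at $e$.
Then $H^0(\fr{j},\GG)^J$ is finite dimensional, and for $0<z<1$,
\[
\tr(z \mid H^0(\fr{j},\GG)^J) = \sum_{\varphi} \int_{K_\varphi}
\det(1-g_{s,z} \mid \fr{r}^*) \, \frac{\tr(g_{s,z} \mid \GG|_e)}{\det(1-g_{s,z} \mid \fr{s}^*)} \, ds,
\]
where $\varphi$ runs over the $J$-conjugacy classes.
\end{lem}
\begin{proof}
The invariants form a finitely generated $\C[\fr{j}]^J$-module supported at the origin,
so they are finite dimensional.
Remove the nilpotent orbits from $\fr{j}$ one at a time, in order of increasing dimension.
The long exact sequences of local cohomology express the left hand side
as the sum over $O$ of the graded Euler characteristics of $H^*_O(\GG)^J$,
provided that these spaces are finite dimensional in each $\Gm$-degree.
\par

We check this and compute the term for $O$.
By the graded syzygy theorem, $\GG$ has a finite resolution by sheaves $E \otimes \mathcal{O}_{\fr{j}}$,
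where $E$ is a finite dimensional representation of $J \times \Gm$.
The local cohomology sheaves of $E \otimes \mathcal{O}_{\fr{j}}$ along the smooth variety $O$
vanish outside the degree $c = \dim\fr{s}$.
In degree $c$, there is an exhaustive filtration whose quotients are the homogeneous bundles on $O$ with fibers
$E \otimes \det\fr{s} \otimes \Sym^n\fr{s}$ for $n \geq 0$.
The $J$-invariant cohomology of such a bundle is the rational cohomology of $Z_J(e)$ with values in the fiber.
It is computed by the complex
\[
\bigl(\Lambda^\bullet\fr{r}^* \otimes E \otimes \det\fr{s} \otimes \Sym^n\fr{s}\bigr)^{K_\varphi},
\]
on which $z \in \Gm$ acts by $g_{1,z}$.
All weights of $\Gm$ on $\fr{s}$ are positive, so only finitely many $n$ contribute to a given degree.
The sum over $n$ converges for $0<z<1$, and
\[
(-1)^c\det(g \mid \fr{s}) \sum_{n \geq 0}\tr(g \mid \Sym^n\fr{s}) = \det(1-g \mid \fr{s}^*)^{-1}
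\]
for $g = g_{s,z}$.
The alternating sum of the $E$ is $\GG|_e$, and the formula follows.
\end{proof}

Fix a cocharacter $\xi \colon \Gm \rightarrow J$ with centralizer $J_\xi$.
Let $\fr{u} \subset \fr{j}$ be the sum of its positive weight spaces, and put $Q = J_\xi\exp(\fr{u})$ and $Y = J/Q$.
For $\varphi$ and $s \in K_\varphi$, put
\begin{gather*}
t = s\,\varphi(\diag(q^{1/2},q^{-1/2})), \qquad
Y^{t,e} = \{gQ \in Y \mid g^{-1}tg \in Q,\ \Ad(g)^{-1}e \in \fr{u}\}, \\
\beta_\varphi(s) = q^{(\dim O)/2} \cdot
\frac{\prod_{k \geq 1}\det(1-q^{-k/2}s \mid \fr{j}_k)}{\prod_{k \geq 0}\det(1-q^{-1-k/2}s \mid \fr{j}_k)}.
\end{gather*}

\begin{prop}\label{vanish}
Let $E$ be a finite dimensional representation of $J_\xi$ all of whose $\xi$-weights are negative.
Regard it as a representation of $Q$. Then
\[
\sum_\varphi \int_{K_\varphi} \beta_\varphi(s)
\left(\int_{gQ \in Y^{t,e}} \tr(g^{-1}tg \mid E) \, d\chi\right) ds = 0.
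\]
\end{prop}
\begin{proof}
Put $X = J \times^Q \fr{u}$.
The natural map $\varpi \colon X \rightarrow \fr{j}$ is proper and $(J \times \Gm)$-equivariant,
and its image consists of nilpotent elements.
A representation $E'$ of $Q \times \Gm$ defines an equivariant bundle $\EE'$ on $X$.
The groups $H^*(X,\EE')^J$ are computed by the complex
$(\Lambda^\bullet\fr{u}^* \otimes \Sym\fr{u}^* \otimes E')^{J_\xi}$.
Hence they vanish if all $\xi$-weights of $E'$ are negative.
\par

The slice $\Sigma = e+\fr{s}$ is transversal to every adjoint orbit which it meets.
So $\widetilde\Sigma = \varpi^{-1}(\Sigma)$ is empty or smooth of the even dimension $2\dim Y - \dim O$,
and $R\varpi_*$ commutes with derived restriction to $\Sigma$.
From now on, let $z = q^{-1/2}$ and $g = g_{s,z} = (t,z)$.
For an equivariant virtual bundle $\mathcal{V}$ on $\widetilde\Sigma$, put
\[
L_{\varphi,s}(\mathcal{V}) = \frac{\tr(g \mid (R\varpi_*\mathcal{V})|_e)}{\det(1-g \mid \fr{s}^*)},
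\]
where the derived fiber is taken on $\Sigma$.
Applying Lemma \ref{ko} to the sheaves $R^i\varpi_*\EE'$, we obtain
\begin{equation}\label{zero}
\sum_\varphi \int_{K_\varphi} \det(1-g \mid \fr{r}^*) \, L_{\varphi,s}(\EE'|_{\widetilde\Sigma}) \, ds = 0
\end{equation}
whenever all $\xi$-weights of $E'$ are negative.
\par

Write $\Lambda_{-y} = \sum_i (-y)^i\Lambda^i$.
Define virtual representations $T_n$ of $Q \times \Gm$ by
\[
\sum_{n \geq 0} T_ny^n = \Lambda_{-y}(\fr{j}/\fr{q}) \cdot \sum_{i \geq 0} y^i\Sym^i(\fr{j}/\fr{u}),
\]
where $\Gm$ acts trivially on $\fr{j}/\fr{q}$ and with weight $2$ on $\fr{j}/\fr{u}$.
No $\xi$-weight of $T_n$ is positive, so \eqref{zero} holds for $E' = E \otimes T_n$.
On $X$, this series represents $\Lambda_{-y}(TX)/\Lambda_{-y}(\fr{j})$.
The normal bundle of $\widetilde\Sigma$ is the constant bundle $\fr{j}/\fr{s}$,
so the series restricts to $\Lambda_{-y}(T\widetilde\Sigma)/\Lambda_{-y}(\fr{s})$.
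Therefore
\[
\sum_\varphi \int_{K_\varphi} \frac{\det(1-g \mid \fr{r}^*)}{\det(1-yg \mid \fr{s})} \,
L_{\varphi,s}(\EE \otimes \Lambda_{-y}(T\widetilde\Sigma)) \, ds = 0
\]
as a power series in $y$.
The last factor is a polynomial in $y$ with coefficients continuous in $s$,
and the eigenvalues of $g$ on $\fr{s}$ have absolute value at most $q^{-1}$.
So the left hand side is holomorphic for $|y|<q$, and we may put $y=1$.
\par

Since $\fr{u}$ is dual to $\fr{j}/\fr{q}$, the line bundle $\det TX$ is trivial, and $g$ acts on it by $z^{2\dim Y}$.
On $\fr{j}/\fr{s} \cong T_eO$, the element $g$ multiplies the Kirillov--Kostant form by $z^2$,
so its determinant is $z^{\dim O}$.
As $\dim\widetilde\Sigma$ is even, we get
\[
L_{\varphi,s}(\EE \otimes \Lambda_{-1}(T\widetilde\Sigma))
= q^{-\dim Y + (\dim O)/2} \, L_{\varphi,s}(\EE \otimes \Lambda_{-1}(T^*\widetilde\Sigma)).
\]
The only fixed point of $g$ on $\Sigma$ is $e$.
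Hence its fixed locus on $\widetilde\Sigma$ is $Y^{t,e}$, which is thus smooth and projective.
By the Lefschetz formula for proper maps \cite[\S5.11]{CG},
$L_{\varphi,s}(\mathcal{V})$ is the Euler characteristic on $Y^{t,e}$ of $\mathcal{V}/\Lambda_{-1}(\mathcal{N}^*)$,
where $\mathcal{N}$ is the normal bundle and each eigenbundle of $g$ is weighted by its eigenvalue.
For $\mathcal{V} = \EE \otimes \Lambda_{-1}(T^*\widetilde\Sigma)$, the denominator cancels
and leaves $\EE \otimes \Lambda_{-1}(T^*Y^{t,e})$.
By the Riemann--Roch and Gauss--Bonnet theorems,
a component $Z$ of $Y^{t,e}$ contributes $\chi(Z)$ times the trace of $t$ on a fiber of $\EE$ over $Z$.
The sum of these terms is the inner integral in the statement.
In view of \eqref{dets}, the proof is complete.
\end{proof}

\subsection{The Plancherel relation for parameters}
We translate Proposition \ref{vanish} into a counterpart of Lemma \ref{test}.

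\begin{prop}\label{dual}
Let $\lambda_0 \in \Phi_2(M)$ be supercuspidal.
Let $u$ be a function on $\Phi(M)$ which vanishes outside the twists of $\lambda_0$, and suppose that
\[
u((\lambda_0)_\nu) = \sum_j c_j\,\omega_\nu(m_j)
\]
for finitely many $c_j \in \C$ and $m_j \in M$ with $\delta_P(m_j)<1$.
Extend $u$ linearly. Then
\[
\int_{\Phi_\temp(G)} u(r_M[\phi]) \, d\hat{p}_G(\phi) = 0.
\]
\end{prop}
\begin{proof}
We may assume that $\lambda_0$ has values in $\LL{K}$.
Put $\tau = \lambda_0|I_F$, $s_0 = \lambda_0(\Fr)$, $H = Z_{\du{G}}(\tau)$ and $H_M = H \cap \du{M}$.
Let $J \subset \LL{G}$ be generated by $H$ and $s_0$.
Since $s_0$ normalizes the finite group $\tau(I_F)$, the quotient $J/H$ is finite cyclic.
The coset $Hs_0$ is the set of values at $\Fr$ of the extensions of $\tau$ to $L$-homomorphisms on $W_F$.
Let $\xi \in X^*(M)_F = X_*(\du{A}_M)$ be the sum of the roots of $N$, so that $\omega_\xi = \delta_P$.
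Then
\[
J_\xi = J \cap \LL{M}, \qquad Q = J \cap \LL{P}, \qquad Y = H/(H \cap \du{P}) \subset \du{G}/\du{P}.
\]
\par

First, we turn $u$ into a function on $J_\xi$.
The fixed space of $s_0$ in $\fr{h}_M$ is $\Lie\du{A}_M$, which is central.
A semisimple automorphism of a nonzero semisimple Lie algebra has nonzero fixed vectors.
Hence $H_M^\circ$ is a torus, and the homomorphism
\begin{equation}\label{tori}
H_M^\circ \times \du{A}_M \rightarrow H_M^\circ, \quad (x,b) \mapsto bxs_0x^{-1}s_0^{-1}
\end{equation}
is surjective.
For $t \in H_Ms_0$, let $\tilde{u}(t)$ be the value of $u$ at the parameter
which extends $\tau$ by $\Fr \mapsto t$ and is trivial on $\SL_2(\C)$.
Put $\tilde{u} = 0$ on the rest of $J_\xi$.
This is a class function supported on the conjugates of the component $H_M^\circ s_0$.
Its pullback by \eqref{tori} is a regular function of $b = q^\nu$, so $\tilde{u}$ is regular.
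Since $\delta_P(m_j)<1$, the function $z \mapsto \tilde{u}(t\xi(z))$ involves only negative powers of $z$.
Therefore $\tilde{u}$ is a linear combination of characters of representations $E$ as in Proposition \ref{vanish}.
\par

Next, we compute $u(r_M[\phi])$.
If $\phi_y$ is a twist of $\lambda_0$, then $y$ has a representative $g$ with $g^{-1}(\phi|I_F)g = \tau$.
So $u(r_M[\phi]) = 0$ unless $\phi|I_F$ is conjugate to $\tau$.
Assume that $\phi|I_F = \tau$. Then only the points $y \in Y$ contribute.
Put $\varphi = \phi|\SL_2(\C)$ and $s = \phi(\Fr,1)$, so that $t = \lambda_\phi(\Fr)$.
Since $H_M^\circ$ is a torus, the nilpotent elements of $\fr{q}$ lie in $\fr{u}$.
Thus $\PP_M^\phi \cap Y = Y^{t,e}$, and
\[
u(r_M[\phi]) = \int_{gQ \in Y^{t,e}} \tilde{u}(g^{-1}tg) \, d\chi.
\]
Also, $\beta(\phi,\dfr{g}) = q^{c/2}\beta_\varphi(s)$, where $c$ depends only on $\tau$.
\par

Finally, we compare the domains of integration.
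For arbitrary $(\varphi,s)$, the last integral vanishes unless $s \in Hs_0$.
If $Z_J(\varphi)$ meets $Hs_0$, then it maps onto $J/H$, so the $J$-class of $\varphi$ is a single $H$-class.
These classes correspond bijectively to the classes of $\theta = (\tau,\varphi)$ in the definition of $\hat{p}_G$.
For such $\varphi$, we can arrange that $K_\varphi \cap Hs_0 = \widetilde{K}_\theta$,
and this coset has mass $|J/H|^{-1}$ in $K_\varphi$.
So the integral in the statement is $q^{c/2}|J/H|$ times the expression in Proposition \ref{vanish} for $\tilde{u}$.
\end{proof}

\subsection{The case of discrete parameters}\label{s.disc}

\begin{proof}[Proof of Theorem \ref{main1}]
We use induction on $\rk G$, so the theorem holds for all proper Levi subgroups. Put
\[
\Delta_M(\phi) = r_M(\Theta_\phi) - \Theta(r_M[\phi]) \in R(M).
\]
If $\phi$ is not discrete, then $\Delta_M(\phi) = 0$ by \eqref{mackey}, Lemma \ref{formal} and the induction hypothesis.
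Suppose that the theorem fails, and take a minimal $M$ such that $\Delta_M(\phi_1) \not= 0$ for some $\phi_1$.
Then $M \not= G$. After a twist, we may assume that $\phi_1 \in \Phi_2(G)$.
\par

By Theorem \ref{stab} (1) and Proposition \ref{basis} (1), we have $\Delta_M(\phi_1) = \Theta(\eta)$ for some $\eta \in \C[\Phi(M)]$.
For $M' \subsetneq M$, the induction hypothesis and transitivity give
\[
\Theta(r^M_{M'}(\eta)) = r^M_{M'}(\Delta_M(\phi_1)) = \Delta_{M'}(\phi_1) = 0.
\]
Since $\Theta$ is injective, Lemma \ref{detect} shows that $\eta$ is a combination of supercuspidal parameters.
So $\Delta_M(\phi_1)$ involves some $\sigma_1 \in \Irr(M)$ with supercuspidal parameter.
By (H2), $\sigma_1$ is supercuspidal.
Let $\Omega$ be the affine variety of its unramified twists.
For $\sigma \in \Omega$, let $c(\phi,\sigma)$ be the coefficient of $\sigma$ in $\Delta_M(\phi)$.
A representation $\sigma \in \Omega$ occurs in $\Theta_{\phi'}$ only if $\phi' = \phi_\sigma$.
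If it occurs in $r_M(\pi)$, then $\pi$ is a constituent of $i_M(\sigma)$.
Together with (H2), these two remarks show that
\begin{equation}\label{inf}
c(\phi,\sigma) \not= 0 \implies \lambda_\phi = \iota(\phi_\sigma).
\end{equation}
\par

Let $b$ be a regular function on $\Omega$.
As $\sigma_1$ is supercuspidal, there is $f \in C_c^\infty(M)$ whose trace is $b(\sigma)$ on $\sigma \in \Omega$,
and zero on all other irreducible representations.
Take $a$ as in Lemma \ref{test} inside the derived group of $G$, and let $n$ be large.
By Lemma \ref{test} and Proposition \ref{basis} (2),
\[
\int r_M(\Theta_\phi)(f_n) \, d\hat{p}_G(\phi) = f_n^G(1) = 0.
\]
The function $u(\phi') = \Theta_{\phi'}(f_n)$ on $\Phi(M)$ vanishes outside the twists of $\phi_{\sigma_1}$.
Cut $f_n$ along the cosets of the common kernel of the unramified characters of $M$.
Since $\delta_P<1$ on the support of $f_n$, this shows that $u$ has the form required in Proposition \ref{dual}.
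Hence $\int \Theta(r_M[\phi])(f_n) \, d\hat{p}_G(\phi) = 0$.
Subtracting, we obtain
\begin{equation}\label{rel}
\int_{\Phi_2(G)} \sum_{\sigma \in \Omega} c(\phi,\sigma) \, \zeta_\sigma(a)^n \, b(\sigma) \, d\hat{p}_G(\phi) = 0,
\end{equation}
where $\zeta_\sigma$ is the central character of $\sigma$.
\par

By \eqref{inf}, only finitely many orbits of unitary twists in $\Phi_2(G)$ can contribute.
Let $\phi_1, \dots, \phi_l$ represent them.
The torus $\Xi$ of unramified characters of $G$ acts on $\Omega$ with closed orbits.
We may therefore choose $b$ to be $\Xi$-invariant, equal to $1$ at $\sigma_1$,
and equal to $0$ at the finitely many $\sigma \notin \Xi\sigma_1$ with some $c(\phi_i,\sigma) \not= 0$.
The characters in $\Xi$ are trivial at $a$, and $c(\phi_\nu,\sigma_\nu) = c(\phi,\sigma)$ for $\omega_\nu \in \Xi$.
So the integrand of \eqref{rel} is constant on each orbit.
\par

Suppose that $(\phi_i,\sigma)$ gives a nonzero term.
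Then $\sigma = (\sigma_1)_\nu$ with $\omega_\nu \in \Xi$.
By \eqref{inf} and Lemma \ref{lang} (3), we have $\phi_i = (\phi_1)_\nu$.
Both $\phi_i$ and $\phi_1$ are tempered, so $\omega_\nu$ is unitary and $i=1$.
It follows that $c(\phi_1,\sigma) = c(\phi_1,\sigma_1)$ and $\zeta_\sigma(a) = \zeta_{\sigma_1}(a)$.
Thus the left hand side of \eqref{rel} is a positive multiple of $c(\phi_1,\sigma_1)\zeta_{\sigma_1}(a)^n$,
which is not zero. This contradiction proves the theorem.
\end{proof}

\subsection{The closure order}

\begin{lem}\label{supp}
\begin{enumerate}
\item
If $\pi$ occurs in $\Theta_\phi$, then $\phi_\pi \geq \phi$.
\item
If $\phi$ is minimal among the parameters occurring in $\eta \in \C[\Phi(G)]$,
then $\Pi_\phi$ is contained in the support of $\Theta(\eta)$.
\item
The stable virtual characters supported on $\{\pi \mid \phi_\pi \geq \phi_1\}$
have the basis $\{\Theta_\phi^\mic \mid \phi \geq \phi_1\}$.
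\end{enumerate}
\end{lem}
\begin{proof}
Let $\pi \hookrightarrow i_M(\tau_\nu)$ be the embedding into the standard module.
By (H1), $\phi_\pi = \iota((\phi_\tau)_\nu)$ is a Langlands decomposition.
By Frobenius reciprocity, $\tau_\nu$ occurs in $r_M(\pi)$.
The coefficients of $\Theta_\phi$ are non-negative, so $\tau_\nu$ occurs in $r_M(\Theta_\phi)$.
By Theorem \ref{main1} and (H2), $r_M[\phi]$ involves a parameter with infinitesimal parameter $\lambda_{\tau_\nu}$.
Lemma \ref{lang} (1) gives $\phi \leq \phi_\pi$. This proves (1).
\par

A member of $\Pi_\phi$ occurs in $\Theta_\phi$, and by (1) it occurs in $\Theta_{\phi'}$ only if $\phi' \leq \phi$.
This gives (2).
By (1), (2) and Proposition \ref{basis} (1), the space in (3) has the basis $\{\Theta_\phi \mid \phi \geq \phi_1\}$.
We conclude by \eqref{tri}.
\end{proof}

Theorem \ref{main2} (1) follows from Lemma \ref{supp} (1),
because $\Theta_{\phi_{\pi'}}$ is a positive combination of standard modules which include $I(\pi')$.

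\subsection{Description of the Aubert involution}
Define $D = \sum_M (-1)^{\rk M} i_M \circ r_M$ on $\C[\Phi_\lambda]$.
By Theorem \ref{main1}, we have $D_G \circ \Theta = \Theta \circ D$.
As in \cite{EM}, we compute the Fourier transform on induced objects.

\begin{prop}\label{fourier}
For $u \in \CC_\lambda$ and $\eta \in \C[\Phi_\lambda]$, we have
$u(D\eta) = (-1)^{\rk\lambda}(\FF u)(\eta)$.
\end{prop}
\begin{proof}
For a supercuspidal $\lambda_M \in \Phi(M)$ with $\iota(\lambda_M) = \lambda$,
let $u_{M,\lambda_M}(\eta)$ be the coefficient of $[\lambda_M]$ in $r_M(\eta)$.
These functionals span $\CC_\lambda$.
Indeed, for $\eta \not= 0$, we can apply Lemma \ref{detect} to a minimal $M$ with $r_M(\eta) \not= 0$.
So we may assume that $u = u_{M,\lambda_M}$.
\par

Take $\sigma \in \Pi_{\lambda_M}$.
It is supercuspidal, and its coefficient in $r_M(\Theta(\eta))$ is $m(\sigma)u(\eta)$ by Theorem \ref{main1}.
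The involution $D_{wM}$ multiplies the coefficient of each supercuspidal representation by $(-1)^{\rk M}$.
Hence Theorem \ref{aubert} gives
\[
u(D\eta) = (-1)^{\rk\lambda} \, u_{wM,w\lambda_M}(\eta),
\]
where $w$ carries the opposite of $P$ to a standard parabolic subgroup.
\par

It remains to see that $\FF u = u_{wM,w\lambda_M}$.
We may assume that $\lambda = \lambda_M$ is adapted.
Since $V_\lambda^\pm \cap \dfr{m} = 0$, the annihilator of $V_\lambda \cap \dfr{n}$ is $V_\lambda^- \cap \dfr{n}$.
By \eqref{piece} and Fubini's theorem for $d\chi$,
\[
u = \int_{gQ \in H_\lambda/Q} \one_{\Ad(g)(V_\lambda \cap \dfr{n})} \, d\chi, \qquad
\FF u = \int_{gQ \in H_\lambda/Q} \one_{\Ad(g)(V_\lambda^- \cap \dfr{n})} \, d\chi.
\]
By \eqref{kappa}, we may use $\kappa$ to transport $\FF u$ to $V_\lambda$.
The result is the first integral with $(Q,\dfr{n})$ replaced by $(\kappa(Q),\dfr{n}^-)$.
By \eqref{piece} for the opposite parabolic subgroup, this is $u_{wM,w\lambda_M}$.
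\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} (2)]
By Proposition \ref{fourier} and \eqref{feu},
\[
\Eu_{\phi'}(D\eta_\phi) = (-1)^{\rk\lambda}\varepsilon_{\phi'}\Eu_{\hat\phi'}(\eta_\phi).
\]
This vanishes unless $\phi' = \hat\phi$.
Hence $D\eta_\phi = (-1)^{\rk\lambda}\varepsilon_\phi\,\eta_{\hat\phi}$, and we apply $\Theta$.
\end{proof}

\subsection{Characterization of $A$-packets}\label{s.char}
For $\phi \in \Phi_\lambda$, put $\ell(\phi) = B(h_\phi,h_\phi)$.
Write $\lambda(v) = \lambda_0(v)|v|^{h_\lambda/2}$, where $\lambda_0$ is bounded and commutes with the hyperbolic element $h_\lambda$.
Put $\ell_\lambda = B(h_\lambda,h_\lambda)$.
The idea of comparing these lengths is taken from \cite{CO}; see also \cite{Lo,CHLLRX}.
\par

We use the optimality of neutral elements \cite{Ke,He} in the following form.
Let $x \in \dfr{g}$ be nilpotent with neutral element $h$.
Let $h'$ be a semisimple element with real eigenvalues on $\dfr{g}$,
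such that $x$ lies in the sum of its eigenspaces with eigenvalues $\geq 2$.
Then $B(h,h) \leq B(h',h')$, and equality forces $h$ and $h'$ to be conjugate modulo the center.

\begin{lem}\label{length}
\begin{enumerate}
\item
If $\phi < \phi'$, then $\ell(\phi) < \ell(\phi')$.
\item
For $\phi \in \Phi_\lambda$, we have $\ell(\phi) + \ell(\hat\phi) \leq \ell_\lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $O'$ be the $\du{G}$-orbit of $e_{\phi'}$.
Every element of $\overline{O'}$ is conjugate to one whose $h_{\phi'}$-weights are $\geq 2$.
So $\ell(\phi) \leq \ell(\phi')$, and equality implies $e_\phi \in O'$.
For $x \in V_\lambda$, we have $[\dfr{g},x] \cap V_\lambda = [\fr{h}_\lambda,x]$.
Hence the $H_\lambda$-orbits in $O' \cap V_\lambda$ are open and closed in it.
Thus $e_\phi \in O'$ would give $\phi = \phi'$. This proves (1).
\par

Write $h_\lambda = h_\phi + h'$.
Then $h'$ commutes with $\phi(\SL_2(\C))$, so that $B(h_\phi,h') = 0$.
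The conormal space of $C_\phi$ at $e_\phi$ is $\{x \in V_\lambda^- \mid [e_\phi,x] = 0\}$,
and it contains an element $x$ of $C_{\hat\phi}^-$.
The $h_\phi$-weights of $x$ are $\geq 0$, and its $h_\lambda$-weight is $-2$.
So its weights for $-h'$ are $\geq 2$.
By optimality, $\ell(\hat\phi) \leq B(h',h') = \ell_\lambda - \ell(\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The parameters $\phi_\psi$ and $\phi_{\hat\psi}$ have the same infinitesimal parameter $\lambda$.
By Lemma \ref{supp} (3) and Theorem \ref{main2} (2), the space in question has the basis
\[
\{\Theta_\phi^\mic \mid \phi \geq \phi_\psi,\ \hat\phi \geq \phi_{\hat\psi}\}.
\]
Let $(e_i,h_i,e_i^-)$ for $i=1,2$ be the two commuting triples of $\psi$.
Then $h_\lambda = h_1+h_2$ and $B(h_1,h_2) = 0$, so that $\ell(\phi_\psi) + \ell(\phi_{\hat\psi}) = \ell_\lambda$.
If $\phi$ indexes a member of the basis, then Lemma \ref{length} gives
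\[
\ell_\lambda = \ell(\phi_\psi) + \ell(\phi_{\hat\psi}) \leq \ell(\phi) + \ell(\hat\phi) \leq \ell_\lambda,
\]
and therefore $\phi = \phi_\psi$ and $\hat\phi = \phi_{\hat\psi}$.
Conversely, $e_2^- \in C^-_{\phi_{\hat\psi}}$ commutes with $e_1$, so it is conormal to $C_{\phi_\psi}$.
This means that $\widehat{\phi_\psi} \geq \phi_{\hat\psi}$.
Hence the basis consists of the single element $\Theta^\mic_{\phi_\psi}$, and $\widehat{\phi_\psi} = \phi_{\hat\psi}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{packets}]
Assertion (1) follows from \eqref{tri}, Lemma \ref{supp} (2) and Lemma \ref{lang} (3).
Assertion (2) is immediate from Theorem \ref{main3},
and (3) follows from Theorem \ref{main2} (2) since $\widehat{\phi_\psi} = \phi_{\hat\psi}$.
\par

For (4), note that $V_\lambda \cap \dfr{m}$ is the fixed space of the torus $\du{A}_M$ in $V_\lambda$.
So the orbits of $H_\lambda \cap \du{M}$ in each $C_\phi \cap \dfr{m}$ are open and closed in it,
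and $\iota$ is strictly increasing.
Hence $i_M(\eta_{\phi_{\psi_M}})$ is $[\phi_\psi]$ plus larger terms, and likewise for $\hat\psi$.
Since $D_G \circ i_M = i_M \circ D_M$, the character $i_M(\Theta^\mic_{\phi_{\psi_M}})$ is supported on \eqref{set}.
By Theorem \ref{main3} and a comparison of leading terms, it equals $\Theta^\mic_{\phi_\psi}$.
\end{proof}

\subsection{A remark on normalizations}\label{s.norm}
We normalized $\Theta_\phi$ by the Plancherel measure.
The main theorems are unaffected if each $\Theta_\phi$, on $G$ and on its Levi subgroups,
is multiplied by a positive constant depending only on the image of $\lambda_\phi$ in $\Phi(G)$.
The next proposition shows that they hold for the Whittaker normalization as well.

\begin{prop}
Suppose that each discrete packet of each Levi subgroup has exactly one generic member for each Whittaker datum.
Fix a Whittaker datum for $G$.
Then $\Theta_\phi$ has exactly one generic constituent, and its coefficient depends only on $\lambda_\phi$.
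\end{prop}
\begin{proof}
The first assertion follows from Rodier's heredity theorem.
Write $\lambda = \iota(\lambda_M)$, where $\lambda_M$ is supercuspidal with dominant exponent.
Take $\sigma \in \Pi_{\lambda_M}$ such that $i_M(\sigma)$ has a generic constituent $\pi$.
A generic constituent of a standard module, realized with dominant exponent, is a subrepresentation \cite{CS,So}.
Hence $\sigma$ occurs in $r_M(\pi)$.
By Theorem \ref{aubert}, $w\sigma$ occurs in $r_{wM}(\hat\pi)$.
So $\hat\pi$ can occur in $\Theta_\phi$ only if $u_{wM,w\lambda_M}(\phi) \not= 0$.
Since $V_\lambda \cap \dfr{n}^- = 0$, this forces $C_\phi = \{0\}$.
Thus the coefficient of $\hat\pi$ in $\Theta_\phi$, as a function on $V_\lambda$, is a multiple of $\one_{\{0\}}$.
By Proposition \ref{fourier}, the coefficient of $\pi$ is a multiple of $\FF\one_{\{0\}} = 1$.
It is nonzero at $\phi = \lambda$, so $\pi$ is the generic constituent of $\Theta_\phi$ for every $\phi \in \Phi_\lambda$.
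\end{proof}

\end{document}
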